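# Optimal preprocessing for bipartite matching with uncertain vertices, and polynomial size for general graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a graph with $k$ uncertain vertices, we want a small graph that determines the maximum matching size after any subset of them is deleted. For bipartite graphs, Fafianie, Kratsch and Quyen achieved $O(k^4)$ vertices, and the best known bound is $O(k^3)$. We achieve $2k^2+2k$ vertices in deterministic polynomial time and show that $k^2/8$ can be necessary. The proof improves the cut-covering lemma of Kratsch and Wahlström from cubic to quadratic size in all digraphs. For non-bipartite graphs we give the first polynomial bound, $O(k^4)$, answering a question of Wahlström.

## 1. Introduction

A *network* is a simple graph $G$ with a set $T$ of $k$ *terminals*, the uncertain vertices. Write $\nu$ for the maximum matching size. A graph $G'$ with $T\subseteq V(G')$ *mimics* $(G,T)$ if there is an integer offset $o$ with
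$$\nu(G-X)=\nu(G'-X)+o\qquad\text{for all }X\subseteq T.$$
In a digraph, an *$(A,B)$-cut* is a vertex set meeting every directed path from $A$ to $B$. It may intersect $A\cup B$.

### Previous results

**Bipartite graphs.** The main theorem of Fafianie, Kratsch and Quyen [4] computes a mimicking graph with $O(k^4)$ vertices in randomized polynomial time. It uses the *cut-covering lemma* of Kratsch and Wahlström [10]. Given a digraph and vertex sets $S,T$, this lemma finds $O(|S||T|r)$ vertices containing a minimum $(A,B)$-cut for all $A\subseteq S$ and $B\subseteq T$, where $r$ is the size of a minimum $(S,T)$-cut.

As Wahlström [12] notes, the lemma yields bipartite matching-mimicking networks with $O(k^3)$ vertices. Koana and Kumabe [8] recently derandomized it, again with a cubic bound. He, Li and Wahlström [6] obtained a quadratic bound for acyclic digraphs, with a randomized algorithm.

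**General graphs.** Small algebraic sketches are known [1], but they are not graphs. Eppstein and Vazirani [3] observed that matching-mimicking networks of some size $f(k)$ exist. General graphs are listed as an open problem in [4], and Wahlström [12] asks whether polynomial size is always possible.

### New results

**Theorem 1.** For every bipartite network, a bipartite mimicking graph with at most $2k^2+2k$ vertices and $O(k^3)$ edges can be computed in deterministic polynomial time.

**Theorem 2.** For every $k$ divisible by 4 there is a bipartite network for which every mimicking graph, bipartite or not, has at least $k^2/8$ vertices.

**Theorem 3.** For every $n$-vertex network, a mimicking graph with $O(k^4)$ vertices can be computed in randomized polynomial time, with error probability at most $2^{-n}$.

Theorem 1 rests on the following cut-covering lemma.

**Theorem 4.** Given a digraph $D$ and $S,T\subseteq V(D)$, one can compute in deterministic polynomial time a set $Z\supseteq S\cup T$ with $|Z\setminus(S\cup T)|\le |S||T|$ that contains a minimum $(A,B)$-cut for all $A\subseteq S$ and $B\subseteq T$.

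Theorems 1 and 2 determine the optimal number of vertices for bipartite graphs up to a constant factor. We do not claim that the edge bound in Theorem 1 or the exponent in Theorem 3 is optimal.

## 2. Quadratic cut covering

Let $D$ be a loopless digraph on $V=\{1,\dots,n\}$. Following [10], call $v\notin S\cup T$ *essential* if, for some $A\subseteq S$ and $B\subseteq T$, it lies in every minimum $(A,B)$-cut.

Kratsch and Wahlström isolate each essential vertex with a product of three linear functions. He, Li and Wahlström use two functions and a topological order. We also use two, but replace the order by damping. Our first function vanishes beyond the cut. The second vanishes on the rest of the cut and is tiny before it. Their product is therefore almost a unit vector.

### 2.1 Explicit generic matrices

To avoid randomness we use matrix blocks in place of random numbers. The next lemma is a variant of the Wronskian construction of Kopparty and Saraf [9], which builds on [2, 5] and was applied to cut covering in [8].

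Put $t=10n^3$ and $\tau=t+n$. For $0\le i\le n$ and $1\le j\le n$, define the integer $t\times\tau$ matrix
$$W_{ij}[a,b]=\frac{d^b}{dz^b}z^{it+a}\Big|_{z=j}\qquad(0\le a<t,\ 0\le b<\tau).$$

**Lemma 5.** Let $(c_{ij})$ be a real matrix with row indices in $\{0,\dots,n\}$ and column indices in $\{1,\dots,n\}$. Suppose it satisfies Hall's condition: any $h$ rows have nonzero entries in at least $h$ columns. Then the block matrix $(c_{ij}W_{ij})$ has full row rank.

*Proof.* Suppose a nontrivial combination of rows, with coefficients $\lambda_{i,a}$, vanishes. Put $f_i=\sum_a\lambda_{i,a}z^{it+a}$, $I=\{i:f_i\ne0\}$ and $h=|I|\le n$.

The polynomials $f_i$ with $i\in I$ have disjoint sets of monomials. They are therefore linearly independent, and their Wronskian $w$ is nonzero. Every exponent in $w$ has the form $\sum_{i\in I}(it+a_i)-\binom h2$ with $0\le a_i<t$. So $w$ has at most $h(t-1)$ nonzero roots, counted with multiplicity.

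For at least $h$ indices $j$, the combination $\sum_{i\in I}c_{ij}f_i$ is nontrivial, and by assumption it vanishes to order at least $\tau$ at $j$. Including it in a basis of the span changes the Wronskian only by a nonzero constant. Hence $w$ vanishes at each such $j$ to order at least $\tau-h+1>t$, a contradiction. ∎

Let $w_0$ bound the absolute values of all entries of the $W_{ij}$. Put $\rho=(n+1)\tau$ and $\Gamma=(\rho w_0)^\rho$. Every block matrix $(c_{ij}W_{ij})$ with $c_{ij}\in\{0,1\}$ has operator norm at most $\Gamma$. If it has full row rank, then by Cramer's rule it has a right inverse of norm at most $\Gamma$. Set
$$\varepsilon=\frac1{4n\Gamma^4}.$$
All these numbers have polynomially many bits.

### 2.2 Two Hall conditions

Fix a vertex $v$ that is essential for $(A,B)$, and a minimum $(A,B)$-cut $C$. Let $L$ be the set reachable from $A\setminus C$ in $D-C$, and let $R=V\setminus(L\cup C)$. There is no arc from $L$ to $R$, and $L\cap B=\emptyset$. We write $N^\pm(\cdot)$ for open and $N^\pm[\cdot]$ for closed out- and in-neighbourhoods.

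**Lemma 6.**

(a) If $X\subseteq(L\cup C)\setminus A$, then $|N^-[X]\cap L|\ge|X|$. The inequality is strict if $v\in X$.

(b) If $X\subseteq(C\cup R)\setminus B$, then $|N^+[X]\cap R|\ge|X|$.

*Proof.* (a) Put $Y=N^-[X]\cap L$, so $X\subseteq C\cup Y$. On any $A$–$B$ path, consider the first vertex in $C\cup Y$. If it were in $X$, it would have a predecessor on the path. That predecessor would lie in $L$ and hence in $Y$, which is impossible.

So $(C\cup Y)\setminus X$ is an $(A,B)$-cut, of size $|C|+|Y|-|X|$. This gives $|Y|\ge|X|$. If $v\in X$, the new cut avoids $v$ and is not minimum, so the inequality is strict.

(b) Put $Y=N^+[X]\cap R$, and consider the last vertex of an $A$–$B$ path in $C\cup Y$. If it were in $X$, it would have a successor. That successor reaches $B$ avoiding $C$, so it lies in $R$ and hence in $Y$, which is impossible. Again $(C\cup Y)\setminus X$ is a cut, so $|Y|\ge|X|$. ∎

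### 2.3 Isolating essential vertices

The following spaces do not depend on $v,A,B$ or $C$. Let $\mathcal A$ consist of all $\alpha:V\to\mathbb R^\tau$ with
$$\sum_{y\in N^-[x]}W_{xy}\alpha(y)=0\qquad(x\notin S).\tag{1}$$
Let $\mathcal B$ consist of all $\beta:V\to\mathbb R^\tau$ with
$$W_{xx}\beta(x)+\varepsilon\sum_{y\in N^+(x)}W_{xy}\beta(y)=0\qquad(x\notin T).\tag{2}$$
Both systems have full row rank by Lemma 5, using the diagonal blocks. Thus
$$\dim\mathcal A=|S|t+n^2,\qquad \dim\mathcal B=|T|t+n^2.$$
Define $u_x(\alpha)=\sum_{y\in N^-(x)}W_{0y}\alpha(y)\in\mathbb R^t$ and
$$\mathcal U=\operatorname{span}\big\{(u_x(\alpha)\otimes\beta(x))_{x\in V}:\alpha\in\mathcal A,\ \beta\in\mathcal B\big\}\subseteq\bigoplus_{x\in V}\mathbb R^t\otimes\mathbb R^\tau.$$
By bilinearity and the choice of $t$,
$$\dim\mathcal U\le\dim\mathcal A\cdot\dim\mathcal B\le\left(|S||T|+\tfrac14\right)t^2.\tag{3}$$

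**Lemma 7.** If $v$ is essential, then every standard unit vector in the summand indexed by $v$ is within Euclidean distance $1/(2n)$ of $\mathcal U$.

*Proof.* Let the unit vector be $e_a\otimes e_b$, and take $A,B,C,L,R$ as in Section 2.2.

*Constructing $\alpha$.* Set $\alpha=0$ outside $L$. Impose the equations (1) for all $x\in(L\cup C)\setminus A$, together with $u_v(\alpha)=e_a$. The last equation is a block row with index $0$, and it involves the same unknowns as the row of $v$. By Lemma 6(a), including its strict case, Hall's condition holds. Lemma 5 gives a solution with $\|\alpha\|\le\Gamma$.

For $x\in R$ we have $N^-[x]\cap L=\emptyset$, so (1) holds there too. Hence $\alpha\in\mathcal A$, and
$$u_v(\alpha)=e_a,\qquad u_x(\alpha)=0\ \ (x\in R),\qquad \|u_x(\alpha)\|\le\Gamma^2\ \ (x\in V).$$

*Constructing $\beta$.* Set $\beta(v)=e_b$ and $\beta=0$ on $C\setminus\{v\}$. The equations (2) for all $x\in L$ involve only values on $L\cup C$. They read
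$$(H+\varepsilon F)\beta_L=-\varepsilon F'e_b,$$
where $H=\operatorname{diag}(W_{xx}:x\in L)$ and $\|F\|,\|F'\|\le\Gamma$. Let $H^+$ be a right inverse of $H$ of norm at most $\Gamma$. Since $\varepsilon\Gamma^2\le1/2$, the vector
$$\beta_L=-\varepsilon H^+(I+\varepsilon FH^+)^{-1}F'e_b$$
is a solution, and $\|\beta_L\|\le2\varepsilon\Gamma^2$.

Now regard the equations (2) for all $x\in(C\cup R)\setminus B$ as an inhomogeneous system in the values on $R$. It has full row rank by Lemmas 6(b) and 5, so it has a solution. This gives $\beta\in\mathcal B$. We need no bound on the values on $R$.

*The product.* The vector $(u_x(\alpha)\otimes\beta(x))_x\in\mathcal U$ equals $e_a\otimes e_b$ at $v$. It vanishes on $R$ and on $C\setminus\{v\}$. Its restriction to $L$ has norm at most $\Gamma^2\cdot2\varepsilon\Gamma^2=1/(2n)$. ∎

**Proof of Theorem 4.** Compute the orthogonal projection $\Pi$ onto $\mathcal U$ by exact rational linear algebra, in polynomial time. Mark a vertex if all $t\tau$ diagonal entries of $\Pi$ in its summand are at least $1-1/(4n^2)$.

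Since $\Pi_{ii}=1-\operatorname{dist}(e_i,\mathcal U)^2$, Lemma 7 shows that every essential vertex is marked. The diagonal of $\Pi$ is nonnegative and sums to $\dim\mathcal U$. So by (3), the number $m\le n$ of marked vertices satisfies
$$m\left(1-\frac1{4n^2}\right)\le|S||T|+\frac14.$$
Hence $m\le|S||T|$.

If more than $|S||T|$ vertices lie outside $S\cup T$, choose an unmarked one, $v$, and *bypass* it as in [10]. That is, add all arcs $xy$ with $x\in N^-(v)$, $y\in N^+(v)$ and $x\ne y$, and delete $v$.

A set avoiding $v$ is an $(A,B)$-cut after this operation exactly when it was one before. Since $v$ is not essential, every minimum cut of the new digraph is a minimum cut of the old one. Recompute the marking and repeat, and let $Z$ be the final vertex set. ∎

The final digraph preserves all minimum $(A,B)$-cut sizes. By Menger's theorem it also preserves the maximum number of vertex-disjoint $A$–$B$ paths.

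## 3. Normal networks

For a network $(G,T)$ on vertex set $V$, write $U=V\setminus T$ and $G_S=G[U\cup S]$. Call $S\subseteq T$ *feasible* if $G_S$ has a perfect matching. Call the network *normal* if $\emptyset$ is feasible.

In a normal network, augmenting a perfect matching of $G[U]$ gives a maximum matching of $G_S$ that covers $U$. Therefore
$$2\nu(G_S)=|U|+\max\{|S'|:S'\subseteq S\text{ feasible}\}.$$
So normal networks with the same terminals and the same feasible sets mimic each other.

The *Tutte matrix* $\Theta$ is the skew-symmetric $V\times V$ matrix with an indeterminate $\pm c_e$ in the two positions of each edge $e$. We use two standard facts (see [11]):

- $\operatorname{rank}\Theta[Y,Y]=2\nu(G[Y])$ for every $Y\subseteq V$.
- A set of columns is independent exactly when some matching covers the corresponding vertices.

**Lemma 8.** In deterministic polynomial time, one can delete non-terminals without changing any $\nu(G-X)$, $X\subseteq T$, and then declare at most $k$ further vertices terminals, so that the network becomes normal.

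*Proof.* Take a maximum matching $M$ of $G[U]$. Using matching computations, extend $V(M)$ to a basis $Y$ of the columns of $\Theta[V,U]$. Then
$$|Y|\le\operatorname{rank}\Theta[U,U]+k=|V(M)|+k.$$
The columns indexed by $U\setminus Y$ are combinations of those indexed by $Y$, and likewise for rows. Deleting $U\setminus Y$ therefore preserves the rank of every principal submatrix containing $U$. Declare the vertices of $Y\setminus V(M)$ terminals. ∎

For Theorems 1 and 3 it now suffices to shrink a normal network with $\ell\le2k$ terminals while preserving its feasible sets.

This also produces matching-mimicking networks in the sense of [3, 12], which preserve the sets $X\subseteq T$ for which $G-X$ has a perfect matching. If Lemma 8 deletes nothing, these sets are preserved. If it deletes a vertex, there are no such sets, and $T$ together with one isolated non-terminal will do.

## 4. Bipartite graphs

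Consider a normal bipartite network with left terminals $T_1$, right terminals $T_2$, and a perfect matching $M$ of $G[U]$. Its *associated digraph* is obtained by directing the edges outside $M$ from left to right and contracting the edges of $M$.

Let $A\subseteq T_1$ and $B\subseteq T_2$. Taking symmetric differences with $M$ shows that $A\cup B$ is feasible exactly when $|A|=|B|$ and the digraph has $|A|$ disjoint $A$–$B$ paths.

In the digraph, $T_1$ consists of sources and $T_2$ of sinks. Conversely, every loopless digraph with this property is associated with a normal bipartite network: split each non-terminal into a matching edge.

**Proof of Theorem 1.** Apply Lemma 8, and then run the algorithm of Theorem 4 on the associated digraph with $T_1,T_2$. Bypassing preserves sources and sinks, and at most $|T_1||T_2|\le k^2$ non-terminals remain. Splitting them gives a bipartite network with the same feasible sets and at most $2k^2+2k$ vertices.

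To reduce the edges, take a non-terminal $x$, say on the left. Let $F$ be the generic biadjacency matrix whose rows are the other left non-terminals and whose columns are all right vertices. By normality, $\dim\ker F=|T_2|+1$.

Choose $Y\subseteq N(x)$ whose coordinate functionals on $\ker F$ form a basis for the span of those indexed by $N(x)$. The coordinate functionals represent the dual of the transversal matroid of $F$, so $Y$ can be found by matching computations.

Let $S$ be feasible. The cofactors of row $x$ in the generic biadjacency matrix of $G_S$, extended by zeros, form a vector in $\ker F$. It is nonzero at a right vertex $y$ of $G_S$ exactly when $G_S-x-y$ has a perfect matching. It is nonzero somewhere on $N(x)$, and hence somewhere on $Y$.

We may therefore delete all edges from $x$ to $N(x)\setminus Y$ without changing the feasible sets. Doing this for each non-terminal in turn bounds their degrees by $2k+1$ and leaves $O(k^3)$ edges. ∎

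**Proof of Theorem 2.** We adapt the lower-bound example of Kratsch and Wahlström for cut sparsifiers (see [6]). Take disjoint terminal pairs $P_i$ and $Q_j$ for $1\le i,j\le k/4$. For each $(i,j)$ add an edge $x_{ij}y_{ij}$, join $x_{ij}$ to both vertices of $P_i$, and join $y_{ij}$ to both vertices of $Q_j$. Put $T_1=\bigcup P_i$ and $T_2=\bigcup Q_j$.

Let $G'$ mimic this network. The function $g(S)=\nu(G_S)-\nu(G_\emptyset)$ is the same for $G$ and $G'$.

*We may assume $G'$ is normal.* Apply Lemma 8 to $G'$. If $Y\setminus V(M)$ contained a vertex $u$, a matching covering $V(M)\cup\{u\}$ would give an $M$-augmenting path from $u$. By maximality of $M$, this path would end at a terminal $s$. That contradicts $g(\{s\})=0$. So the lemma only deletes vertices. Afterwards $G$ and $G'$ have the same feasible sets, namely those with $g(S)=|S|/2$.

*We may assume $G'$ is bipartite.* Since $g(T_1)=0$, the matching $M$ is maximum in $G'_{T_1}$, and it exposes exactly $T_1$. The Gallai–Edmonds theorem [11] gives a set $X$ such that:

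- $G'_{T_1}-X$ has $|X|+|T_1|$ odd components, all factor-critical;
- its even components have perfect matchings;
- the vertices of $T_1$ lie in distinct odd components.

Let $A\cup B$ be feasible, with $A\subseteq T_1$ and $B\subseteq T_2$, so $|A|=|B|$. In a perfect matching of $G'_{A\cup B}$, each of the $|X|+|A|$ odd components avoiding $T_1\setminus A$ sends an edge to $X\cup B$. Thus each sends exactly one, and these edges cover $X\cup B$.

Contract each odd component to a vertex, named after its terminal if it has one. Delete the even components and all edges inside $X\cup T_2$. The result is bipartite, with $T_1$ and $T_2$ on opposite sides. Feasible sets remain feasible by the previous paragraph. No new feasible sets arise, since factor-criticality lets us extend a perfect matching back to $G'$.

*Counting.* In the associated digraph, the minimum $(A,B)$-cut size is $g(A\cup B)$. As $g(P_i\cup Q_j)=1$, some single vertex $z_{ij}$ is a $(P_i,Q_j)$-cut. It is not a terminal, because every vertex of $P_i$ reaches every vertex of $Q_j$ and terminals are never interior to paths.

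For index sets $I,J$ of size one or two, the vertices $z_{ij}$ with $(i,j)\in I\times J$ separate $\bigcup_{i\in I}P_i$ from $\bigcup_{j\in J}Q_j$. The minimum cut between these sets has size $|I||J|$. Hence all the $z_{ij}$ are distinct. Each corresponds to two vertices of $G'$, which gives $2(k/4)^2=k^2/8$ vertices. ∎

## 5. General graphs

In a non-bipartite graph, a Tutte set certifying infeasibility may leave arbitrarily many nontrivial odd components. We first contract odd sets until every Tutte set leaves only $O(\ell^2)$ such components. A dimension argument then finishes the reduction.

Let $(G,T)$ be normal with $\ell$ terminals, and let $M$ be a perfect matching of $G[U]$. We assume $\ell\ge2$, since otherwise only $\emptyset$ is feasible and we can delete $U$. Write $\delta(K)$ for the set of edges leaving $K$, and put $d=2\ell-2$.

### 5.1 A Jacobian of low degree

Work over the field $\mathbb Q(c)$ of rational functions in the edge variables, and order $U$ before $T$. Let $p_S$ be the Pfaffian of $\Theta[U\cup S,U\cup S]$. Its monomials correspond to the perfect matchings of $G_S$. Put $p=p_\emptyset\ne0$.

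Let $P$ be the unique $V\times T$ matrix with $P[T,T]=I$ and $\Theta[U,V]P=0$. Write $a_x$ for its row $x$. Then $Q=P^{\mathsf T}\Theta P$ is the Schur complement of $\Theta[U,U]$, so
$$\operatorname{Pf}Q[S,S]=p_S/p.\tag{4}$$
The matrix $\Theta P$ vanishes on the rows $U$, and every derivative of $P$ vanishes on the rows $T$. Hence
$$\partial Q/\partial c_{xy}=\pm\,a_x\wedge a_y,\qquad\text{where } a\wedge b=a^{\mathsf T}b-b^{\mathsf T}a.\tag{5}$$
We identify a skew-symmetric $T\times T$ matrix with its $\binom\ell2$ entries above the diagonal.

Let $r$ be the rank of the Jacobian of these entries of $Q$. By the Jacobian criterion, $r$ is also their transcendence degree. Choose entries $q_1,\dots,q_r$ and edges $e_1,\dots,e_r$ such that
$$\Delta=\det\left(c_{e_j}\frac{\partial q_i}{\partial c_{e_j}}\right)_{i,j}\ne0,$$
with $\Delta=1$ if $r=0$. Put $J=p^d\Delta$.

**Lemma 9.** $J$ is a polynomial. Every monomial $\prod_ec_e^{m(e)}$ of $J$ satisfies $m(\delta(x))=d$ for $x\in U$ and $m(\delta(x))\le d$ for $x\in T$.

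*Proof.* Fix an irreducible polynomial in $\mathbb Q[c]$, with valuation $\operatorname{val}$ and valuation ring $\mathcal O$. Up to sign, every maximal minor of $P$ is a maximal minor of $\Theta[U,V]$ divided by $\det\Theta[U,U]=p^2$. So it has valuation at least $-2\operatorname{val}p$.

Choose an $\ell\times\ell$ submatrix $B$ of $P$ minimizing $\operatorname{val}\det B$. By Cramer's rule, every $a_x$ is an $\mathcal O$-combination of the rows of $B$. Thus every $a_x\wedge a_y$ is an $\mathcal O$-combination of the rows of the second compound matrix of $B$, whose determinant is $(\det B)^{\ell-1}$. This includes the standard unit vectors, which are $a_x\wedge a_y$ with $x,y\in T$.

By (5), the minor $\det(\partial q_i/\partial c_{e_j})$ is, up to sign, the determinant of $r$ such wedges together with $\binom\ell2-r$ unit vectors. Therefore
$$\operatorname{val}\Delta\ge(\ell-1)\operatorname{val}\det B\ge-d\operatorname{val}p.$$
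This holds for every irreducible polynomial, so $J$ is a polynomial.

Now grade by degree in the variables of $\delta(x)$. If $x\in U$, then $p$ is homogeneous of degree 1, and by (4) every $q_i$ is homogeneous of degree 0. If $x\in T$, then $p$ has degree 0, at most $\ell-1$ of the $q_i$ have degree 1, and the others have degree 0. The operators $c_e\,\partial/\partial c_e$ preserve these degrees, which proves the second claim. ∎

Fix the exponent vector $m$ of any monomial of $J$. Call $K\subseteq U$ *shrinkable* if
$$|K|\ge3,\qquad |M\cap\delta(K)|=1,\qquad m(\delta(K))\le d.$$
Such a set has odd size.

### 5.2 Shrinking odd sets

**Lemma 10.** If $K$ is shrinkable and $S$ is feasible, then $G_S$ has a perfect matching with exactly one edge in $\delta(K)$.

*Proof.* Substitute $\lambda c_e$ for $c_e$ for all $e\in\delta(K)$. Since $K$ is odd, every $p_{S'}$ becomes divisible by $\lambda$. Let $\tilde p_{S'}$ be its coefficient of $\lambda$. We must show $\tilde p_S\ne0$.

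The matching $M$ shows that $\tilde p\ne0$. By (4), every entry of $Q$ is then regular at $\lambda=0$. Evaluation at $\lambda=0$ defines a ring homomorphism $f\mapsto\tilde f$ on the $\mathbb Q$-algebra generated by these entries.

The operators $c_e\,\partial/\partial c_e$ commute with the substitution and with the evaluation. So $\lambda^{-d}J$ is regular at $\lambda=0$, with value
$$\tilde p^{\,d}\det\left(c_{e_j}\,\partial\tilde q_i/\partial c_{e_j}\right).$$
This value is nonzero, because $J$ has a monomial of degree at most $d$ in $\lambda$. Hence $\tilde q_1,\dots,\tilde q_r$ are algebraically independent.

Let $f=\operatorname{Pf}Q[S,S]$, which is nonzero by (4). Since $q_1,\dots,q_r$ is a transcendence basis for the entries of $Q$, there is a relation
$$\sum_j g_j(q_1,\dots,q_r)f^j=0$$
with rational polynomials $g_j$ and $g_0\ne0$. If $\tilde f=0$, then $g_0(\tilde q_1,\dots,\tilde q_r)=0$, which is impossible. So $\tilde p_S/\tilde p=\tilde f\ne0$. ∎

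**Rule 1.** If $K$ is shrinkable, replace it by a single non-terminal. Join this vertex to $y\notin K$ whenever $y$ has a neighbour $x\in K$ such that $G[K\setminus\{x\}]$ has a perfect matching.

A set $S$ is feasible afterwards exactly when $G_S$ has a perfect matching with one edge in $\delta(K)$. By Lemma 10, the feasible sets do not change.

Put $b=8\ell^2$.

**Lemma 11.** Suppose no set is shrinkable. Let $S\subseteq T$ and $X\subseteq U\cup S$ be such that $G_S-X$ has at least $|X|$ odd components. Then at most $b$ edges of $M$ meet $X$ and contain no isolated vertex of $G_S-X$.

*Proof.* Give the edges the weights $\mu=m+(d+1)\mathbf 1_M$, and put $d'=2d+1$. By Lemma 9, non-terminals have weighted degree $d'$ and terminals have weighted degree at most $d'$.

Consider the odd components of $G_S-X$ that contain no terminal. Suppose $s$ of them are singletons and $s'$ are larger. Then $s+s'\ge|X|-\ell$.

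Each larger one, $K$, has $\mu(\delta(K))\ge d'+1$. Indeed, either $|M\cap\delta(K)|\ge3$, or $|M\cap\delta(K)|=1$ and $m(\delta(K))\ge d+1$. All edges of $G$ leaving these components end in $X\cup T$. Thus
$$d'(s+s')+s'\le d'(|X|+\ell),$$
and so $s'\le2\ell d'$.

The $s$ singletons are matched by $M$ to distinct vertices of $X$. The number of other edges of $M$ meeting $X$ is therefore at most
$$|X|-s\le\ell+s'\le\ell+2\ell(4\ell-3)\le b.\qquad∎$$

### 5.3 Eliminating matching edges

A *missing pair* for $xy\in M$ consists of distinct nonadjacent vertices $u\in N(x)\setminus\{y\}$ and $w\in N(y)\setminus\{x\}$.

**Rule 2.** If $xy\in M$ has no missing pair, delete $x$ and $y$.

This preserves the feasible sets. A perfect matching either uses $xy$, or uses edges $xu,yw$ that can be replaced by $uw$. In the other direction, add $xy$.

Suppose neither rule applies. Write $M=\{f_1,\dots,f_h\}$, choose a missing pair $u_i,w_i$ for each $f_i$, and define
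$$z_i=(a_{u_i}\wedge a_{w_i})\otimes(1,i,\dots,i^{b-1}).$$
The second factor plays the role of the uniform matroid in [10].

**Rule 3.** If Rules 1 and 2 do not apply and $z_i$ is a $\mathbb Q(c)$-linear combination of $z_1,\dots,z_{i-1}$, add the edge $u_iw_i$.

**Lemma 12.** Rule 3 preserves the feasible sets.

*Proof.* Suppose an infeasible set $S$ becomes feasible. Then $u_i,w_i\in U\cup S$, and $G_S-u_i-w_i$ has a perfect matching. So the Tutte matrix of $G_S$ has a kernel of dimension exactly two. Extend a basis $\alpha,\beta$ of it by zeros to $V$.

Both vectors are annihilated by $\Theta[U,V]$, so $\alpha=P\alpha_T$ and $\beta=P\beta_T$. The linear functional $\varphi(Z)=\alpha_T^{\mathsf T}Z\beta_T$ therefore satisfies
$$\varphi(a_u\wedge a_w)=\alpha(u)\beta(w)-\alpha(w)\beta(u).$$
For $u\ne w$, this is nonzero exactly when $u,w\in U\cup S$ and the other columns of the Tutte matrix of $G_S$ are independent. Equivalently, $G_S$ has a matching that exposes exactly $u$ and $w$. In particular, $\varphi(a_{u_i}\wedge a_{w_i})\ne0$.

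By Tutte's theorem and parity, there is a set $X$ such that $G_S-X$ has at least $|X|+2$ odd components. Every matching of $G_S$ exposes vertices in at least two of them.

So if $\varphi(a_{u_j}\wedge a_{w_j})\ne0$, then $u_j$ and $w_j$ lie in different components of $G_S-X$. The three-edge path between them through $f_j$ shows that $f_j$ meets $X$. Neither end of $f_j$ is an isolated vertex of $G_S-X$, since each has a neighbour there. By Lemma 11, there are at most $b$ such indices $j$.

Apply $\varphi\otimes\mathrm{id}$ to the linear relation in Rule 3. This gives a nontrivial dependence among at most $b$ distinct vectors $(1,j,\dots,j^{b-1})$, contradicting the nonsingularity of Vandermonde matrices. ∎

### 5.4 Proof of Theorem 3

Apply Lemma 8, and then apply the rules exhaustively, recomputing $M,P,J$ and $m$ after each step. Each step either reduces the number of vertices or adds an edge, so there are $O(n^3)$ steps.

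At the end the $z_i$ are linearly independent, so $|M|\le b\binom\ell2\le4\ell^4$. The graph then has at most $8\ell^4+\ell=O(k^4)$ vertices. It remains to implement the steps in polynomial time.

*Ranks.* The entries of $P$ are polynomials of degree at most $n$ divided by $p^2$. All required ranks and nonsingular submatrices can therefore be found by substituting random integers with polynomially many bits. By the Schwartz–Zippel lemma, the error probability is exponentially small.

*Finding $m$.* By Lemma 9, $J$ has degree at most $d$ in each variable. By (5), it can be evaluated in polynomial time at any integer point where $p\ne0$.

We use the isolation lemma of Klivans and Spielman [7]. Take any nonempty family of vectors in $\{0,\dots,d\}^E$, and independent uniform weights $\omega_e\in\{0,\dots,2d|E|\}$. Then the vector of minimum weight is unique with probability at least $1/2$.

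Draw such weights for $E=E(G)$, together with large random integers $\xi_e$. For each edge $f$, substitute
$$c_e=\xi_ey^{\omega_e}\quad(e\ne f),\qquad c_f=z\,\xi_fy^{\omega_f}.$$
Recover the resulting polynomial in $y,z$ by interpolation on a random grid. Except with exponentially small probability, the grid avoids the zeros of $p$, and the $\xi_e$ cause no accidental cancellation.

The exponents of $z$ in the coefficient of the lowest power of $y$ are then exactly the values $m(f)$ over the minimum-weight monomials of $J$. We can thus recognize successful isolation and read off $m$. Repeating polynomially many times makes the failure probability exponentially small.

*Finding a shrinkable set.* Try each edge $uv\in M$ in both orders, and each $w\in U\setminus\{u,v\}$. Give the edges of $M\setminus\{uv\}$ infinite capacity and every other edge $e$ capacity $m(e)$. Compute a minimum edge cut separating $\{v,w\}$ from $T\cup\{u\}$. A shrinkable set exists exactly when one of these cuts has value at most $d$, and the side containing $v$ is then such a set.

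There are polynomially many randomized steps, so the total error probability can be made at most $2^{-n}$. ∎
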